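\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\fdp}{\mathrm{FDP}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bI}{\mathbf I}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{\bfseries Near-optimal Strong Gaussian Approximation for High-dimensional Non-stationary Time Series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Simultaneous inference over time calls for a Gaussian approximation of an entire high-dimensional trajectory. We prove a Koml\'os--Major--Tusn\'ady-type theorem for non-stationary time series whose error is optimal, up to logarithmic factors, jointly in the sample size $n$ and the dimension $d$. If the series has $q>2$ moments and its dependence decays at a sufficient polynomial rate, then all its partial sums can be coupled with those of a Gaussian series having the same covariances, with error of order $d^{1/2-1/q}n^{1/q}$. Under light tails and geometric decay the order is $\sqrt d$. The bounds hold in the Euclidean and in the maximum norm, and are matched by lower bounds for i.i.d.\ vectors. The covariance matrices may be singular and may change arbitrarily with time. The proof replaces dyadic conditioning by a transport of the whole path. As an application, we couple the linearized statistics for time-varying correlations with a Gaussian field at all times and bandwidths, and bracket the false discovery proportion process of every step-up rule.
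\end{abstract}

\section{Introduction}

Error criteria for time-varying multiple testing are functionals of a trajectory. For example, \citet{LBW} test the $p(p-1)/2$ correlations of a locally stationary series at every $t\in[0,1]$. They measure the error by $\mathrm{AuFDR}_r=\E\|\fdp(\cdot)\|_{L^r[0,1]}$, where $\fdp(t)$ is the false discovery proportion at time $t$, and their analysis rests on a Gaussian approximation over hyperrectangles. A step-up rule, however, counts how many statistics exceed each threshold, and the corresponding events are not hyperrectangles. In their proof the approximation error is paid once for each hypothesis, which forces $p^{16}=o(nb)$ at bandwidth $b$.

A strong approximation treats all such functionals at once. Given centered vectors $X_1,\dots,X_n\in\R^d$ with partial sums $S_k$, it constructs on the same probability space a Gaussian process $(T_k)$ for which $\max_{k\le n}|S_k-T_k|$ is small. In fixed dimension the optimal error is $n^{1/q}$ under $q$ moments and $\log n$ under exponential moments \citep{KMT}, and results of this kind underlie much of the inference theory for non-stationary time series. In growing dimension there has been a gap. The bounds that are optimal in $n$ involve high or unspecified powers of $d$ and require well-conditioned covariances. The bounds that allow $d$ to be large do not go below $n^{1/4}$.

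We close this gap up to logarithmic factors. For a non-stationary series with $q$ moments of size $M$ and sufficiently fast polynomial decay of dependence, we construct a Gaussian process with the same covariances such that
\begin{equation}\label{eq:intro}
\Big(\E\max_{k\le n}|S_k-T_k|^2\Big)^{1/2}\le C M\,d^{1/2-1/q}\,n^{1/q}\log^7 n .
\end{equation}
For independent vectors bounded by $B$, the error is at most $CB\sqrt d\,\log^4n$. The exponents of $d$ and $n$ cannot be improved, even if only the last sum $S_n$ is to be approximated. Thus coupling the whole path costs no more, up to logarithms, than coupling its endpoint. No condition is placed on the eigenvalues of any covariance matrix or on how the distribution changes with time. To our knowledge, the joint rate is new already for i.i.d.\ bounded vectors.

\subsection{Related work on strong and high-dimensional Gaussian approximation}

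The theorem of \citet{KMT} was extended to non-identically distributed variables by \citet{Sakh}, and to vectors by \citet{Einmahl} and \citet{Zaitsev}; see the survey of \citet{ZaitsevSurvey}. For non-identically distributed vectors, these results ask that the sequence can be cut into blocks with well-conditioned covariances. For time series, \citet{WuZhou} treated non-stationary vector processes and \citet{BLW} obtained the optimal rate for stationary scalar ones. \citet{KW} reached the optimal rate for non-stationary vectors of fixed dimension under an eigenvalue lower bound; see also \citet{BKW} and \citet{GeLiu}. Where they apply, the optimal-rate theorems are sharper than ours by logarithmic factors.

In growing dimension, couplings of the single sum $S_n$ were developed by \citet{Zhai}, \citet{EMZ}, \citet{Bonis} and \citet{FK}, and for non-stationary series by \citet{LYZ}. The closest result for the whole path is that of \citet{MS}, who apply an endpoint coupling block by block. The errors of the blocks accumulate, and their bound is $M\sqrt n\,(d/n)^{e}$, up to logarithms, with $e\le1/4$ however many moments exist. In \eqref{eq:intro} the exponent is $1/2-1/q$.

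A separate literature compares probabilities of hyperrectangles \citep{CCK,CCW}. For independent sums with unrestricted covariance its rate has recently been improved to $n^{-1/3}$ \citep{GZ} and then to $n^{-1/2}$ \citep{LM,CCKK}. These results allow $d\gg n$ but do not give a coupling.

Our proof borrows several ideas. Transport along a Gaussian interpolation, with the velocity estimated by Stein's method, comes from \citet{LNP}, \citet{Bonis} and \citet{FK}. \citet{Chatterjee} used Stein's method within a dyadic scheme for the simple random walk. The reweighting in Section~\ref{sec:spread} is the scatter equation of \citet{Maronna}, and \citet{Cohen} used a similar reweighting to bound leverage scores. Our telescoping resembles a paraproduct \citep{Bony}. The new ingredient is the family of operators in Section~\ref{sec:spread}, together with its use to keep the velocity small at every time point.

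Section~\ref{sec:pre} describes the setting, Section~\ref{sec:met} the construction, and Section~\ref{sec:theo} the main theorems. Section~\ref{sec:app} returns to time-varying correlations and Section~\ref{sec:con} concludes. The proofs are in the Appendix.

\section{Preliminaries}\label{sec:pre}

\textbf{Notations.} Throughout, $n\ge2$, $1\le d\le n$, $[n]=\{1,\dots,n\}$ and
\[
L=1+\lceil\log_2n\rceil,\qquad\text{so that } L\ge 2\text{ and } n^{1/L}\le2 .
\]
We write $|\cdot|$ for the Euclidean norm and $|\cdot|_\infty$ for the maximum norm. The symbol $|\cdot|_*$ denotes one of the two, fixed in advance, and $\|V\|_q=(\E|V|_*^q)^{1/q}$. The relation $a\lesssim b$ means $a\le Cb$, where $C$ is an absolute constant unless stated otherwise.

\subsection{High-dimensional Non-stationary Time Series}

Let $(\xi_j)_{j\in\mathbb Z}$ be independent and $\cF_j=(\dots,\xi_{j-1},\xi_j)$. We consider centered, square-integrable vectors
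\begin{equation}\label{eq:model}
X_j=G_j(\cF_j)\in\R^d,\qquad S_k=\sum_{j\le k}X_j,\qquad j,k\in[n].
\end{equation}
The measurable filters $G_j$ need not be related to each other, so locally stationary series and series with breaks are included. Let $X_{j,i}^*$ be $X_j$ with $\xi_{j-i}$ replaced by an independent copy. The physical dependence measure of \citet{Wu} and its tail sums are
\[
\delta_q(i)=\max_{j\in[n]}\|X_j-X^*_{j,i}\|_q,\qquad \Theta_q(m)=\sum_{i\ge m}\delta_q(i).
\]

\subsection{The Strong Approximation Error}

A \emph{Gaussian analogue} of $(S_k)$ is a centered Gaussian process $(T_k)_{k\in[n]}$ with $\Cov(T_k,T_l)=\Cov(S_k,S_l)$ for all $k,l$, defined on an extension of the probability space. We study
\[
\Delta_n=\Big\|\max_{k\le n}|S_k-T_k|_*\Big\|_2 .
\]

\begin{remark}[Range of dimensions]
For a weakly dependent series of size $M$, an independent Gaussian analogue already has $\Delta_n$ of order $M\sqrt n$ up to logarithms. Theorem~\ref{thm:lower} shows that this order cannot be improved at $d=n$. Nothing is lost, therefore, by assuming $d\le n$.
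\end{remark}

\section{Methodology}\label{sec:met}

The main work concerns a special class of martingale differences, to which \eqref{eq:model} will be reduced by blocking. Let $\zeta=(\zeta_0,\dots,\zeta_n)$ have independent components, let $B>0$, and suppose that
\begin{equation}\label{eq:core}
D_j=f_j(\zeta_{j-1},\zeta_j)\in\R^d,\qquad \E(D_j\mid\zeta_{j-1})=0,\qquad |D_j|_*\le B .
\end{equation}
Independent centered bounded vectors are a special case. Put $\beta=B$ for the Euclidean norm and $\beta=B\sqrt d$ for the maximum norm, so that $|D_j|\le\beta$. Fix a moment order $s\ge L$.

\subsection{Smoothing and Interpolation of Paths}

A path is an element $y=(y(k))_{k\in[n]}$ of $\R^{dn}$. Let $\Omega=[n]\times\{x:|x|_*\le B\}$, and let $\mu$ be the measure on $\Omega$ whose $j$th slice is the law of $D_j$. For $\omega=(j,x)\in\Omega$, define the \emph{step} $\varphi(\omega)$ by $\varphi(j,x)(k)=x\one\{j\le k\}$. The path of partial sums is $W=\sum_j\varphi(j,D_j)$. Since the $D_j$ are uncorrelated, its covariance matrix is $\Sigma=\int\varphi\varphi^\top\dd\mu$. Let $T\sim N(0,\Sigma)$.

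Let $I$ run over the dyadic intervals $((l-1)2^i,l2^i]$ with $0\le i<L$. Take independent $\gamma_I\sim N(0,\bI_d)$ and define the noise path
\[
N(k)=\beta\sqrt{sL}\sum_{I\ni k}\gamma_I .
\]
Each coordinate of $N(k)$ has standard deviation $\beta L\sqrt s$. With $\zeta$, $T$ and $N$ independent, we interpolate by
\begin{equation}\label{eq:Z}
Z_\lambda=\sqrt{1-\lambda}\,W+\sqrt\lambda\,T+N,\qquad 1/n\le\lambda\le1 .
\end{equation}
The path $Z_{1/n}$ is close to $W$, and $Z_1$ is close to $T$. It remains to move the law of $Z_{1/n}$ to that of $Z_1$ by a small displacement.

\subsection{Spreading a Step over Its Neighbors}\label{sec:spread}

For $r\in\{0,\dots,L-1\}$, put $\alpha=2^{-r}$. We build a kernel $k_r$ on $\Omega\times\Omega$ in passes, starting from $\Omega'=\Omega$.
\begin{enumerate}
\item Scan $j=1,\dots,n$ and cut $[n]$ into consecutive intervals. An interval $I$ is closed as soon as the set $F=\Omega'\cap(I\times\R^d)$ has $\mu(F)\ge2d/\alpha$. Such an $F$ is a \emph{full group}. The part of $\Omega'$ after the last cut is the \emph{remainder group} of the pass, and on it we set $k_r(\omega,\cdot)=0$.
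\item For each full group $F$, choose a positive definite solution of
\begin{equation}\label{eq:scatter}
\bA=\frac{\beta^2}{n}\bI_d+\int_Fw(x)\,xx^\top\dd\mu,\qquad w(x)=\min\Big\{1,\frac{\alpha}{x^\top\bA^{-1}x}\Big\},
\end{equation}
with $w(0)=1$. Let $E_F=\{(j,x)\in F:x^\top\bA^{-1}x\le\alpha\}$. For $\omega=(j,x)\in E_F$ and $\omega'=(j',x')\in\Omega$, set
\[
k_r(\omega,\omega')=\one_F(\omega')\,w(x')\,x'^\top\bA^{-1}x .
\]
\item If the pass had no full group, stop. Otherwise replace $\Omega'$ by $\bigcup_F(F\setminus E_F)$ and repeat.
\end{enumerate}
Lemma~\ref{lem:kernel} shows that this construction is well defined. Write
\[
\cK_rg(\omega)=\int k_r(\omega,\omega')g(\omega')\dd\mu(\omega'),\qquad \varphi_r=\cK_r\varphi .
\]
For $\omega\in E_F$, the \emph{spread step} $\varphi_r(\omega)$ rises to almost the same height as $\varphi(\omega)$, but it does so across the whole group, using the directions in which the group varies. For $r=L-1$ there is no full group, so $\varphi_{L-1}=0$.

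\subsection{Coupling via Transport}

The derivative in $\lambda$ of the law of $Z_\lambda$ is a second-order expression in the steps. Gaussian integration by parts turns one step into a scalar weight and leaves the other as a velocity. With the original steps, the velocity at time $k$ collects contributions from all $j\le k$ and is too large.

We instead telescope along a chain $\varphi\to\varphi_{r_0}\to\varphi_{r_0+1}\to\dots\to\varphi_{L-1}=0$. In the link that ends at $\varphi_r$, the velocity factor is a difference of two consecutive members of the chain. At a given time this difference is appreciable only on $O(L)$ groups, and its total size is proportional to $2^{r/2}$. The weight has size proportional to $2^{-r/2}$. Every link therefore contributes the same order, and there are at most $L$ links.

\begin{remark}[Comparison with the dyadic scheme]
In the classical construction, an error at the end of a block reaches its midpoint through the matrix $\Sigma_1(\Sigma_1+\Sigma_2)^{-1}$, where $\Sigma_1$ and $\Sigma_2$ are the covariances of the two halves. Without regularity conditions this matrix can have arbitrarily large norm. Our construction uses neither such conditioning nor a local limit theorem.
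\end{remark}

\section{Theoretical Results}\label{sec:theo}

\begin{theorem}[Bounded Increments]\label{thm:core}
Assume \eqref{eq:core}. For every $s\ge L$ there are, on an extension of the probability space, independent vectors $Y_j\sim N(0,\Cov(D_j))$ such that
\[
\Big\|\max_{k\le n}\Big|\sum_{j\le k}(D_j-Y_j)\Big|_*\Big\|_s\le C\,sL^3B\sqrt d ,
\]
where $C$ is an absolute constant.
\end{theorem}

The coupling depends on $s$. By Markov's inequality with $s=L+x$, the maximal error exceeds $eC(L+x)L^3B\sqrt d$ with probability at most $e^{-x}$.

\begin{theorem}[Strong Gaussian Approximation]\label{thm:main}
Let $(X_j)$ follow \eqref{eq:model}. In each of the following cases there is a Gaussian analogue satisfying the stated bound.

(i) If $q\in(2,\infty)$, $A>0$ and $\Theta_q(m)\le M(m+1)^{-A}$ for all $m\ge0$, then
\[
\Delta_n\le C_{q,A}\,M\sqrt n\,\Big(\frac dn\Big)^{\min\left\{\frac12-\frac1q,\ \frac{A}{2A+1}\right\}}L^7 .
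\]
In particular, $\Delta_n\le C_{q,A}\,M\,d^{1/2-1/q}n^{1/q}L^7$ whenever $A\ge(q-2)/4$.

(ii) If $\max_j\|X_j\|_{2L}\le M$ and $\Theta_2(m)\le M/\sqrt n$ for an integer $m\ge1$, then
\[
\Delta_n\le C\,mM\sqrt d\,L^4 .
\]

(iii) If the $X_j$ are independent and $q\in(2,\infty)$, then
\[
\Delta_n\le C\,d^{1/2-1/q}\Big(\sum_{j\le n}\E|X_j|_*^q\Big)^{1/q}L^4 .
\]
\end{theorem}

Under geometric decay one can take $m\asymp\log n$ in (ii). With sub-Weibull tails the error is then $\sqrt d$ times the scale of the data times a power of $\log n$. Part (iii) is, up to logarithms, a multivariate Sakhanenko bound without any regularity of the covariances.

\begin{theorem}[Optimality]\label{thm:lower}
For all $d\le n$ and $q\in(2,\infty]$, and for either norm, there are i.i.d.\ centered $X_j\in\R^d$ with $\|X_j\|_q\le1$ such that every Gaussian analogue satisfies
\[
\E|S_n-T_n|_*\ge c\,d^{1/2-1/q}n^{1/q},
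\]
where $c>0$ is an absolute constant.
\end{theorem}

The proof adapts the lattice example of \citet{Zhai}. An i.i.d.\ sequence satisfies the hypothesis of Theorem~\ref{thm:main}(i) for every $A$, with $M=2\|X_1\|_q$. Hence, up to logarithms, Theorem~\ref{thm:core} and Theorem~\ref{thm:main}(ii)--(iii) are optimal in $n$ and $d$, and so is Theorem~\ref{thm:main}(i) when $A\ge(q-2)/4$. In particular, $\Delta_n=o(M\sqrt n)$ can be achieved when $d$ is below $n$ by a power of $\log n$, and cannot be achieved in general when $d\asymp n$.

\section{Application to Time-varying Correlations}\label{sec:app}

We use the model of \citet{LBW}. The centered errors are $\epsilon_{j,i}=G_i(t_j,\cF_j)$ for $i\in[p]$, where $t_j=j/n$ and the $\xi_j$ are i.i.d. Let $\gamma_{i,l}(t)$ and $\rho_{i,l}(t)$ be their local covariances and correlations. Put $\cH=\{(i,l):1\le l<i\le p\}$ and $d=|\cH|\le n$. For a lag $h$, let $e_{j,i,l}$ be the centered version of $(\epsilon_{j,i}-\epsilon_{j-h,i})(\epsilon_{j,l}-\epsilon_{j-h,l})$, and set $e_{j,i,l}=0$ for $j\le h$. Up to the factor $\sqrt{nb}$, the leading stochastic term of their difference-based correlation estimator is
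\begin{align*}
\vartheta_{i,l}(t,b)&=\frac1{\sqrt{nb}}\sum_{j=1}^nK\Big(\frac{t_j-t}{b}\Big)\Xi_{j,i,l},\\
\Xi_{j,i,l}&=\frac{e_{j,i,l}}{2\{\gamma_{i,i}(t_j)\gamma_{l,l}(t_j)\}^{1/2}}-\frac{\rho_{i,l}(t_j)}4\Big\{\frac{e_{j,i,i}}{\gamma_{i,i}(t_j)}+\frac{e_{j,l,l}}{\gamma_{l,l}(t_j)}\Big\}.
\end{align*}
Let $K$ be a fixed, compactly supported kernel of bounded variation. We assume that, for constants $c_0,C_0,\kappa>0$ and $\chi\in(0,1)$, uniformly in $i$ and $t$,
\begin{equation}\label{eq:appass}
\E e^{c_0|G_i(t,\cF_0)|^{2\kappa}}\le C_0,\quad \|G_i(t,\cF_k)-G_i(t,\cF_k^*)\|_4\le C_0\chi^k,\quad\gamma_{i,i}(t)\ge c_0,\quad h\le C_0\log n,
\end{equation}
where $\cF_k^*$ is $\cF_k$ with $\xi_0$ resampled.

Consider statistics $\tau_{i,l}(t)=|m_{i,l}(t)+\vartheta_{i,l}(t,b_{i,l})/v_{i,l}(t)|$ with measurable noncentralities $m_{i,l}(t)$ and scales $v_{i,l}(t)\ge c_0$, and bandwidths $b_{i,l}\ge b_n$. Let $c=(c_{i,l,k})$ be critical values that do not increase in $k$. The \emph{step-up rule} rejects the largest set $\cR=\cR(t;c)\subset\cH$ such that $\tau_{i,l}(t)\ge c_{i,l,|\cR|}$ for all $(i,l)\in\cR$. The Benjamini--Hochberg and Benjamini--Yekutieli rules have this form, with normal or bootstrap $P$-values. Let $\cH_0(t)$ be the set of true nulls at time $t$. A superscript $g$ indicates that $\Xi$ is replaced by a centered Gaussian array $\Xi^g$ with the same covariances.

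\begin{theorem}[Coupling of the Rejection Process]\label{thm:app}
Under \eqref{eq:appass}, the array $\Xi^g$ can be constructed so that
\[
\max_{(i,l)\in\cH}|\vartheta_{i,l}(t,b)-\vartheta^g_{i,l}(t,b)|\le\frac{\mathcal E_n}{\sqrt{nb}}\quad\text{for all }t\in[0,1],\ b>0,
\]
where $\|\mathcal E_n\|_2\le CpL^{5+1/\kappa}$ and $C$ depends only on $K$ and the constants in \eqref{eq:appass}. For $\varepsilon>0$, put $\pi_n=CpL^{5+1/\kappa}/(c_0\varepsilon\sqrt{nb_n})$. With probability at least $1-\pi_n$,
\begin{equation}\label{eq:sandwich}
\cR^g(t;c+\varepsilon)\subset\cR(t;c)\subset\cR^g(t;c-\varepsilon)\quad\text{for all $t$ and all $c$}.
\end{equation}
Consequently, for every $r\in[1,\infty]$,
\[
\E\|\fdp^-\|_{L^r[0,1]}-\pi_n\le\mathrm{AuFDR}_r\le\E\|\fdp^+\|_{L^r[0,1]}+\pi_n ,
\]
where $\fdp^\pm(t)=|\cH_0(t)\cap\cR^g(t;c\mp\varepsilon)|/\max\{1,|\cR^g(t;c\pm\varepsilon)|\}$.
\end{theorem}

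Both $\varepsilon$ and $\pi_n$ can tend to zero as soon as $p^2L^{10+2/\kappa}=o(nb_n)$. The first two conclusions are pathwise, so they also cover data-driven bandwidths and critical values. The theorem concerns the leading stochastic term. For a feasible statistic, the error from linearization and variance estimation must be added to $\varepsilon$; we do not reanalyze that error here.

\section{Conclusion}\label{sec:con}

We have determined, up to logarithmic factors, the rate of strong Gaussian approximation for non-stationary time series as a function of both sample size and dimension, with no condition on the covariances. Three questions remain open. We have not identified the exact power of the logarithm. We do not know whether the exponent in Theorem~\ref{thm:main}(i) is optimal when $A<(q-2)/4$. Finally, inference also requires an estimate of the covariance structure, and it would be useful to have a bootstrap of comparable pathwise accuracy.

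\appendix
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

\section{Technical Appendix}

Put $c_*=1$ for scalars and for the Euclidean norm, and $c_*=\sqrt L$ for the maximum norm. We use three published results.

\textbf{(F1)} \citep[Theorem 4.1]{Pinelis}. For martingale differences $U_j\in\R^d$ and $u\ge2$,
\[
\Big\|\max_k\Big|\sum_{j\le k}U_j\Big|_*\Big\|_u\lesssim u\Big(\sum_j\|U_j\|_u^u\Big)^{1/u}+c_*\sqrt u\,\Big\|\sum_j\E\big(|U_j|_*^2\mid\text{past}\big)\Big\|_{u/2}^{1/2}.
\]
In particular, the left side is $\lesssim c_*u(\sum_j\|U_j\|_u^2)^{1/2}$. For the maximum norm, the cited theorem is applied in $\ell_a$ with $a=\max\{2,\log d\}\le L$. This space is $(2,\sqrt{a-1})$-smooth, and its norm is within a factor $e$ of $|\cdot|_\infty$.

\textbf{(F2)} \citep[Theorem 2.2]{Pisier}. If $\Gamma$ is standard Gaussian, $f$ is smooth and integrable, and $u\ge2$, then $\|f(\Gamma)-\E f(\Gamma)\|_u\lesssim\sqrt u\,\big\||\nabla f(\Gamma)|\big\|_u$.

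\textbf{(F3)} \citep[Theorem 8.2.1]{AGS}. Let $(P_\lambda)$ be a weakly continuous curve of probability measures on a Euclidean space, indexed by a compact interval. Suppose that it solves $\partial_\lambda P_\lambda+\nabla\cdot(v_\lambda P_\lambda)=0$ in distributions, for a Borel field $v$ with $\iint|v_\lambda|^2\dd P_\lambda\dd\lambda<\infty$. Then there is a random absolutely continuous curve $(z_\lambda)$ such that $z_\lambda\sim P_\lambda$ for every $\lambda$ and $\dot z_\lambda=v_\lambda(z_\lambda)$ for almost every $\lambda$.

Lemmas~\ref{lem:kernel}--\ref{lem:transfer} are stated and proved in Appendix~\ref{app:B}. The first two are used for Theorem~\ref{thm:core}, and the third is deduced from it.

\subsection{Proof of Theorem \ref{thm:core}}

In Steps 1--4 we fix $\lambda\in[1/n,1)$. Put $\theta=\sqrt{1-\lambda}$ and $\Gamma=\sqrt\lambda T+N$, so that $Z_\lambda=\theta W+\Gamma$. The matrix $\bC=\Cov(\Gamma)=\lambda\Sigma+\Cov(N)$ is nonsingular, because the dyadic intervals include the singletons. Let $\langle y,z\rangle=y^\top\bC^{-1}z$, with norm $|\cdot|_\bC$. For this inner product, $\Gamma$ is a standard Gaussian vector.

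\emph{Step 1: sizes of the steps.} The set $\{j,\dots,2^{L-1}\}$ is a disjoint union of at most $L$ dyadic intervals $I$. Thus $\varphi(j,x)=\beta\sqrt{sL}\sum_Iz_I\one_I$, with at most $L$ terms, each having $z_I=x/(\beta\sqrt{sL})$. Since $\bC\succeq\Cov(N)$,
\begin{equation}\label{eq:raw}
|\varphi(j,x)|_\bC^2\le\sum_I|z_I|^2\le1/s .
\end{equation}
Since $\lambda\Sigma\preceq\bC$, we have $\int\langle\varphi,z\rangle^2\dd\mu\le|z|_\bC^2/\lambda$ for every path $z$. Moreover $\langle\varphi_r,z\rangle=\cK_r\langle\varphi,z\rangle$. Lemma~\ref{lem:kernel}(i) therefore gives
\begin{equation}\label{eq:spread}
|\varphi_r(\omega)|_\bC^2\le2^{-r}/\lambda,\qquad\int\langle\varphi_r,z\rangle^2\dd\mu\le L|z|_\bC^2/\lambda .
\end{equation}

Let $r_0$ be the smallest $r\le L-1$ with $2^{-r}\le\lambda/s$, and let $r_0=L-1$ if there is none. In both cases $r_0\ge1$ and $2^{1-r_0}>\lambda/s$. For $r_0\le r\le L-1$ and $u\in[0,1]$, define
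\[
\varphi_{r,u}=(1-u)\varphi_r^-+u\varphi_r,\qquad \varphi_{r_0}^-=\varphi,\qquad\varphi_r^-=\varphi_{r-1}\quad(r>r_0).
\]
These segments join $\varphi$ to $\varphi_{L-1}=0$. By \eqref{eq:raw}, \eqref{eq:spread} and convexity,
\begin{equation}\label{eq:seg}
|\varphi_{r,u}(\omega)|_\bC^2\le\min\{2^{1-r}/\lambda,\,1/s\},\qquad\int\langle\varphi_{r,u},z\rangle^2\dd\mu\le L|z|_\bC^2/\lambda .
\end{equation}

\emph{Step 2: the derivative of the law.} Let $f$ be smooth and compactly supported on $\R^{dn}$, and let $\partial_g$ denote the derivative in direction $g$. Put $g_j=\varphi(j,D_j)$, $g_{n+1}=0$ and $h_j=g_j+g_{j+1}$. The path $Z_\lambda-\theta h_j$ does not depend on $\zeta_j$. The conditional mean of $D_j$ given all variables other than $\zeta_j$ is zero. Hence $\E\,\partial_{g_j}f(Z_\lambda-\theta h_j)=0$. Also $\Sigma=\sum_j\E g_jh_j^\top$, because $D_j$ and $D_{j+1}$ are uncorrelated. Differentiating \eqref{eq:Z} and integrating by parts in $T$, we obtain
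\begin{equation}\label{eq:deriv}
\frac{\mathrm d}{\mathrm d\lambda}\E f(Z_\lambda)=\frac12\sum_{j=1}^n\big\{\E\,\partial_{\tilde g_j}\partial_{\tilde h_j}f(Z_\lambda)-\E\Psi(g_j,h_j)\big\}.
\end{equation}
Here a tilde indicates an independent copy of $\zeta$, and
\[
\Psi(g,h)=\theta^{-1}\{\partial_gf(Z_\lambda)-\partial_gf(Z_\lambda-\theta h)\}.
\]

\emph{Step 3: telescoping.} Let $g_j^{r,u}=\varphi_{r,u}(j,D_j)$, $g_{n+1}^{r,u}=0$ and $h_j^{r,u}=g_j^{r,u}+g_{j+1}^{r,u}$. A dot denotes the derivative in $u$. Omitting indices, we have
\begin{align*}
\frac{\mathrm d}{\mathrm du}\Psi(g,h)&=\int_0^1\partial_{\dot g}\partial_hf(Z_\lambda-u'\theta h)\dd u'+\partial_{\dot h}\partial_gf(Z_\lambda-\theta h),\\
\frac{\mathrm d}{\mathrm du}\,\partial_{\tilde g}\partial_{\tilde h}f(Z_\lambda)&=\partial_{\dot{\tilde g}}\partial_{\tilde h}f(Z_\lambda)+\partial_{\dot{\tilde h}}\partial_{\tilde g}f(Z_\lambda).
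\end{align*}
The chain ends at $g=h=0$. Each of the two expressions in \eqref{eq:deriv} therefore equals minus the sum over $r$ of the integral over $u$ of the corresponding derivative.

For paths $v,w$, define
\begin{equation}\label{eq:psi}
\Lambda(w)=\exp\{-\langle w,\Gamma\rangle-|w|_\bC^2/2\},\qquad\psi(v,w)=\langle v,\Gamma+w\rangle\Lambda(w).
\end{equation}
For a smooth compactly supported $F$ and fixed $y$, a Gaussian change of measure gives $\E F(y+\Gamma-w)=\E[F(y+\Gamma)\Lambda(w)]$. Differentiating in $w$ gives
\[
\E\,\partial_vF(y+\Gamma-w)=\E[F(y+\Gamma)\psi(v,w)].
\]
We apply this identity conditionally on $\zeta$ and $\tilde\zeta$, with $F=\partial_of$ and $o$ the dotted direction. Note that $\psi(v,0)=\langle v,\Gamma\rangle$. Write $\E_\zeta$ for the expectation over $\zeta$ with $\Gamma$ fixed, and set
\begin{equation}\label{eq:U}
U(o,v,w)=\sum_{j=1}^n\big\{o_j\psi(v_j,w_j)-\E_\zeta[o_j\langle v_j,\Gamma\rangle]\big\}.
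\end{equation}
Then \eqref{eq:deriv} becomes
\begin{equation}\label{eq:cont}
\frac{\mathrm d}{\mathrm d\lambda}\E f(Z_\lambda)=\E\big[V_\lambda^\top\nabla f(Z_\lambda)\big],
\end{equation}
where the random path $V_\lambda$ does not depend on $f$ and is given by
\[
V_\lambda=\frac12\sum_{r=r_0}^{L-1}\int_0^1\Big\{\int_0^1U(\dot g^{r,u},h^{r,u},u'\theta h^{r,u})\dd u'+U(\dot h^{r,u},g^{r,u},\theta h^{r,u})\Big\}\dd u .
\]

\emph{Step 4: size of the velocity.} Fix a time $k$ and a unit vector $a\in\R^d$. Let $\ell_{k,a}$ and $\sigma_r=\sigma_{r,k}(a)$ be as in Lemma~\ref{lem:kernel}. Then $a^\top\varphi(\omega)(k)=\ell_{k,a}(\omega)$ and $a^\top\varphi_r(\omega)(k)=\cK_r\ell_{k,a}(\omega)$. Now
\[
\dot\varphi_{r,u}=(\varphi-\varphi_r^-)-(\varphi-\varphi_r).
\]
Let $o_j$ be either $a^\top\dot g_j^{r,u}(k)$ or $a^\top\dot h_j^{r,u}(k)$. Lemma~\ref{lem:kernel}(ii) gives
\[
|o_j|\lesssim\sigma_{r-1}+\sigma_r,\qquad\sum_j\E o_j^2\lesssim2^r(\sigma_{r-1}+\sigma_r)^2 .
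\]
By \eqref{eq:seg}, the second and third arguments of every $U$ in $V_\lambda$ satisfy the hypotheses of Lemma~\ref{lem:moment} with $\eta=2\min\{2^{1-r}/\lambda,1/s\}^{1/2}$ and $R=4L/\lambda$. In the bound of that lemma the factors $2^{-r/2}$ and $2^{r/2}$ cancel, so $\|a^\top U(k)\|_s\lesssim s\sqrt L\,(\sigma_{r-1}+\sigma_r)/\lambda$. Therefore
\begin{equation}\label{eq:vel}
\|a^\top V_\lambda(k)\|_s\lesssim\frac{s\sqrt L}{\lambda}\sum_{r=0}^{L-1}\sigma_{r,k}(a).
\end{equation}

\emph{Step 5: the coupling.} The path $V_\lambda$ is jointly measurable in $\lambda$ and the underlying variables. Hence $v_\lambda(z)=\E(V_\lambda\mid Z_\lambda=z)$ has a version that is Borel in $(\lambda,z)$. By \eqref{eq:cont} and \eqref{eq:vel}, fact (F3) applies to the laws of $Z_\lambda$, $1/n\le\lambda\le1$. We sample the curve $(z_\lambda)$ from its conditional law given $z_{1/n}=Z_{1/n}$. Minkowski's and Jensen's inequalities give
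\[
\|a^\top(z_1-Z_{1/n})(k)\|_s\le\int_{1/n}^1\|a^\top V_\lambda(k)\|_s\dd\lambda\lesssim sL^{3/2}\sum_{r=0}^{L-1}\sigma_{r,k}(a).
\]
Next we sample $(T',N')$ from the conditional law of $(T,N)$ given $T+N=z_1$. Then $T'\sim N(0,\Sigma)$, so its increments $Y_j$ are independent with the required laws. We have
\[
W-T'=(1-\sqrt{1-1/n})\,W-n^{-1/2}T-N+(Z_{1/n}-z_1)+N' .
\]
At time $k$ and in direction $a$, the first term is at most $\beta$ in absolute value. The second has $L^s$ norm $\lesssim\beta\sqrt s$, and the two noise terms have $L^s$ norm $\lesssim sL\beta$. As $\sigma_{r,k}(a)\ge\beta$, it follows that
\begin{equation}\label{eq:dir}
\|a^\top(W-T')(k)\|_s\lesssim sL^{3/2}\sum_{r=0}^{L-1}\sigma_{r,k}(a)\qquad\text{for all $k$ and $a$}.
\end{equation}

Let $e_1,\dots,e_d$ be the standard basis. The measures $\nu_{r,k}$ of Lemma~\ref{lem:kernel} have mass at most $5Ld$ and are carried by $\{|x|_*\le B\}$. For the Euclidean norm this gives $\sum_i\sigma_{r,k}(e_i)^2\le6LdB^2$. By \eqref{eq:dir} and Minkowski's inequality,
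\[
\|(W-T')(k)\|_s\le\Big(\sum_i\|e_i^\top(W-T')(k)\|_s^2\Big)^{1/2}\lesssim sL^3B\sqrt d .
\]
For the maximum norm we have $\sigma_{r,k}(e_i)^2\le6LdB^2$ for each $i$, so each coordinate obeys the same bound. Taking the maximum over times, or over times and coordinates, costs a factor of at most $(nd)^{1/s}\le4$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Put $X_j=0$ for $j>n$. Let $X_j^{(m)}=\E(X_j\mid\xi_{j-m+1},\dots,\xi_j)$, with $X_j^{(0)}=0$ and $X_j^{(\infty)}=X_j$. For fixed $i$, the vectors $X_j^{(i+1)}-X_j^{(i)}$ are martingale differences when $j$ runs backwards. By Jensen's inequality their $L^q$ norms are at most $\delta_q(i)$. We apply (F1) and sum over $i$. For an interval $I$ and $0\le m<m'\le\infty$, this gives
\begin{equation}\label{eq:maxineq}
\Big\|\max_{k\in I}\Big|\sum_{j\in I,\,j\le k}(X_j^{(m')}-X_j^{(m)})\Big|_*\Big\|_q\lesssim c_*q\,|I|^{1/2}\,\Theta_q(m).
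\end{equation}
In parts (i) and (ii), we choose a block length $m$ and put $\zeta_l=(\xi_j:(l-1)m<j\le lm)$.

\subsubsection{Proof of (i)}

Replacing $q$ by $\min\{q,4A+2\}$, we may assume that $A\ge(q-2)/4$. This implies $A\ge1/2-1/q$. Constants in this part depend on $q$ and $A$. Let $b=M(n/d)^{1/q}$, and let $m=2^{i_0}$ be the largest power of two not exceeding $(n/d)^{2/q}$. Then $M\sqrt m\le b$. Since $2A/q\ge1/2-1/q$,
\begin{equation}\label{eq:tail}
\sqrt n\,\Theta_2(m)\lesssim M\sqrt n\,(d/n)^{2A/q}\le b\sqrt d .
\end{equation}

Split $X^{(m)}$ into at most $L$ layers: $X^{(1)}$ for $i=0$, and $X^{(2^i)}-X^{(2^{i-1})}$ for $1\le i\le i_0$. Cut the time axis for layer $i$ into blocks of length $2^i$. Let $U_{i,l}$ be the sum of layer $i$ over its $l$th block, and let $U_{i,l}^*$ be the largest norm of a partial sum within that block. For fixed $i$, the $U_{i,l}$ with odd $l$ are independent, and so are those with even $l$. By \eqref{eq:maxineq},
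\begin{equation}\label{eq:layer}
\|U_{i,l}^*\|_q\lesssim c_*M2^{i(1/2-A)},\qquad\sum_l\|U_{i,l}^*\|_q^q\lesssim c_*^qM^qn=(c_*b)^qd .
\end{equation}
The second bound holds because at most $2n2^{-i}$ blocks meet $[n]$ and $q(1/2-A)\le1$.

Let $U'_{i,l}$ be the centered version of $U_{i,l}\one\{|U_{i,l}|_*\le c_*b\}$, and put $U''_{i,l}=U_{i,l}-U'_{i,l}$. By \eqref{eq:layer},
\[
\sum_l\|U''_{i,l}\|_2^2\le4(c_*b)^{2-q}\sum_l\|U_{i,l}\|_q^q\lesssim c_*^2b^2d .
\]
Applying (F1) to odd and even $l$ separately, we get
\begin{equation}\label{eq:big}
\Big\|\max_k\Big|\sum_{l\le k}U''_{i,l}\Big|_*\Big\|_2\lesssim c_*^2b\sqrt d .
\end{equation}

Call $((l-1)m,lm]$ the $l$th long block. The variables $U'_{i,\cdot}$ of layer $i$ inside one long block are bounded by $2c_*b$. By \eqref{eq:layer}, their second moments sum to $\lesssim c_*^2M^2m\le c_*^2b^2$. By (F1) with $u=2L$, the largest norm of their partial sums has $L^{2L}$ norm
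\begin{equation}\label{eq:small}
\lesssim Lc_*b+c_*^2\sqrt L\,b\lesssim L^{3/2}b .
\end{equation}
Let $H_l$ be the sum, over all layers, of the $U'_{i,\cdot}$ inside the $l$th long block. It is a centered function of $(\zeta_{l-1},\zeta_l)$, and $\|H_l\|_{2L}\lesssim L^{5/2}b$.

The difference $S_k-\sum_{l\le k/m}H_l$ consists of four parts. We bound the $L^2$ norm of the maximum over $k$ for each.
\begin{itemize}
\item The sum $\sum_{j\le k}(X_j-X_j^{(m)})$ contributes $\lesssim c_*b\sqrt d$, by \eqref{eq:maxineq} and \eqref{eq:tail}.
\item In each layer, the last incomplete block contributes at most $\|\max_lU^*_{i,l}\|_q\lesssim c_*bd^{1/q}$, by \eqref{eq:layer}.
\item In each layer, the $U''$ of the complete blocks contribute $\lesssim c_*^2b\sqrt d$, by \eqref{eq:big}.
\item In each layer, the $U'$ of the complete blocks inside the last incomplete long block contribute $\lesssim L^{3/2}b$, by \eqref{eq:small} and $n^{1/(2L)}\le2$.
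\end{itemize}
The total is $\lesssim L^{5/2}b\sqrt d$. Lemma~\ref{lem:transfer} gives $\Delta_n\lesssim L^{13/2}b\sqrt d$. Since $b\sqrt d=M\sqrt n\,(d/n)^{1/2-1/q}$, this proves (i).

\subsubsection{Proof of (ii)}

Let $H_l=\sum_{(l-1)m<j\le lm}X_j^{(m)}$. Every sum of the $|X_j^{(m)}|_*$ over one block has $L^{2L}$ norm at most $mM$. Together with \eqref{eq:maxineq}, this gives
\[
\|H_l\|_{2L}\le mM,\qquad\Big\|\max_k\Big|S_k-\sum_{l\le k/m}H_l\Big|_*\Big\|_2\lesssim c_*M+mM .
\]
The claim follows from Lemma~\ref{lem:transfer}.

\subsubsection{Proof of (iii)}

Put $b^q=d^{-1}\sum_j\E|X_j|_*^q$ and $\zeta_j=X_j$. Let $H_j$ be the centered version of $X_j\one\{|X_j|_*\le b\}$. Then $|H_j|_*\le2b$ and $\sum_j\|X_j-H_j\|_2^2\le4b^2d$. By (F1), $\|\max_k|S_k-\sum_{j\le k}H_j|_*\|_2\lesssim c_*b\sqrt d$. Lemma~\ref{lem:transfer} gives $\Delta_n\lesssim L^4b\sqrt d$, as claimed. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

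Consider first the Euclidean norm, and let $b=(n/d)^{1/q}$. With probability $d/n$, let $X_j$ be uniform on $\{\pm be_1,\dots,\pm be_d\}$; otherwise let $X_j=0$. Then $\|X_j\|_q=1$, $S_n\in b\mathbb Z^d$ and $\Cov(S_n)=b^2\bI_d$. Thus $T_n=bg$ with $g$ standard Gaussian, and
\[
\E|S_n-T_n|\ge\frac b{\sqrt d}\sum_{i=1}^d\E\,\mathrm{dist}(g_i,\mathbb Z)=cb\sqrt d .
\]

For the maximum norm, let $d'\in(d/2,d]$ be a power of two, and let $\mathbf H$ be a $d'\times d'$ Hadamard matrix. Take the above example $X_j'$ in dimension $d'$ and put $X_j=(\mathbf HX_j',0)$. Then $|X_j|_\infty=|X_j'|$. Almost surely $T_n=(\mathbf HT_n',0)$, where $T'_n$ is Gaussian with the covariance of $S_n'$. Since $\mathbf H/\sqrt{d'}$ is orthogonal, $|S_n-T_n|_\infty\ge|S_n'-T_n'|$, and the first case applies. \qed

\subsection{Proof of Theorem \ref{thm:app}}

Constants here depend on $K$ and on those in \eqref{eq:appass}. We apply Theorem~\ref{thm:main}(ii), in the maximum norm, to $X_j=(\Xi_{j,i,l})_{(i,l)\in\cH}$. The tail condition gives $\|\Xi_{j,i,l}\|_{2L}\lesssim L^{1/\kappa}$. Since $d^{1/(2L)}\le2$, we may take $M\asymp L^{1/\kappa}$. By the Cauchy--Schwarz inequality, each coordinate has $L^2$ dependence measure $\lesssim\chi^{k-h}$ at lag $k$, so $\delta_2(k)\lesssim\sqrt n\,\chi^{k-h}$. Hence $\Theta_2(m)\le M/\sqrt n$ for some $m\lesssim L$. As $\sqrt d\le p$, we obtain $\Delta_n\lesssim pL^{5+1/\kappa}$.

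Let $\Xi^g$ be the increments of the Gaussian analogue. Summation by parts gives the first claim, with
\[
\mathcal E_n=\{\sup|K|+\mathrm{TV}(K)\}\max_k|S_k-T_k|_\infty ,
\]
where $\mathrm{TV}$ denotes total variation. By Markov's inequality, with probability at least $1-\pi_n$ we have $|\tau_{i,l}(t)-\tau_{i,l}^g(t)|\le\varepsilon$ for all $i,l,t$.

Call a set $\cR$ admissible if each of its statistics is at least $c_{i,l,|\cR|}$. Unions of admissible sets are admissible, so the step-up rule rejects the union of all of them. On the above event, a set admissible for $(\tau^g,c+\varepsilon)$ is admissible for $(\tau,c)$. Likewise, a set admissible for $(\tau,c)$ is admissible for $(\tau^g,c-\varepsilon)$. This proves \eqref{eq:sandwich}, which implies $\fdp^-\le\fdp\le\fdp^+$ at all times. Off the event, we use that $\fdp$ and $\fdp^-$ lie in $[0,1]$. \qed

\section{Additional Technical Proofs}\label{app:B}

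\subsection{Lemma \ref{lem:kernel} and its Proof}

\begin{lemma}\label{lem:kernel}
The construction in Section~\ref{sec:spread} is well defined, stops after at most $L$ passes, and has the following properties.

(i) For every $\omega$, $\int k_r(\omega,\cdot)^2\dd\mu\le2^{-r}$. For every $g\in L^2(\mu)$, $\int(\cK_rg)^2\dd\mu\le L\int g^2\dd\mu$.

(ii) For each $k\in[n]$ there is a measure $\nu_{r,k}$ on $\Omega$, of mass at most $5Ld$, with the following property. For a unit vector $a$, put
\[
\ell_{k,a}(j,x)=(a^\top x)\one\{j\le k\},\qquad\sigma_{r,k}(a)^2=\beta^2+\int(a^\top x)^2\dd\nu_{r,k}.
\]
Then
\[
\sup_\Omega|\ell_{k,a}-\cK_r\ell_{k,a}|\le2\sigma_{r,k}(a),\qquad\int(\ell_{k,a}-\cK_r\ell_{k,a})^2\dd\mu\le4\cdot2^r\sigma_{r,k}(a)^2 .
\]
\end{lemma}

\textbf{Proof.} Write $\alpha=2^{-r}$ and $\varrho=\beta^2/n$. The right side of \eqref{eq:scatter} is a continuous map of the compact convex set $\{\bA:\varrho\bI_d\preceq\bA\preceq\varrho\bI_d+\int_Fxx^\top\dd\mu\}$ into itself. By Brouwer's theorem it has a fixed point. On $F\setminus E_F$ we have $w(x)\,x^\top\bA^{-1}x=\alpha$, so
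\[
\alpha\,\mu(F\setminus E_F)\le\int_Fw\,x^\top\bA^{-1}x\dd\mu=\mathrm{tr}\{\bA^{-1}(\bA-\varrho\bI_d)\}\le d .
\]
Thus $\mu(F\setminus E_F)\le\mu(F)/2$, and each pass at least halves the mass of $\Omega'$. The initial mass is $n$ and a full group has mass at least $2$. Hence there are at most $L$ passes and at most $n$ full groups in total. Each time slice has mass at most one, so every group has mass less than $2d/\alpha+1$. The sets $E_F$ and the remainder groups of all passes partition $\Omega$.

Since $w\le1$ on $F$ and $w=1$ on $E_F$, for every $y\in\R^d$,
\begin{equation}\label{eq:quad}
\int_{E_F}(x^\top\bA^{-1}y)^2\dd\mu\le\int_Fw^2\,(x^\top\bA^{-1}y)^2\dd\mu\le y^\top\bA^{-1}y .
\end{equation}
Taking for $y$ the vector component of $\omega\in E_F$ gives the first claim in (i). For $g\in L^2(\mu)$, put $y=\int_Fw\,g\,x\dd\mu$. On $E_F$ we have $\cK_rg(j,x)=x^\top\bA^{-1}y$. By the Cauchy--Schwarz inequality and \eqref{eq:quad},
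\[
y^\top\bA^{-1}y=\int_Fg\,w\,x^\top\bA^{-1}y\dd\mu\le\Big(\int_Fg^2\dd\mu\Big)^{1/2}(y^\top\bA^{-1}y)^{1/2}.
\]
Using \eqref{eq:quad} once more, we obtain
\begin{equation}\label{eq:contract}
\int_{E_F}(\cK_rg)^2\dd\mu\le y^\top\bA^{-1}y\le\int_Fg^2\dd\mu .
\end{equation}
The groups of one pass are disjoint, so summing \eqref{eq:contract} over all full groups proves (i).

For (ii), call a group \emph{active} if it is a remainder group, or a full group whose time interval contains $k$. Each pass has at most two active groups. Let $\nu_{r,k}=\alpha\sum_{F\text{ active}}\mu|_F$. Its mass is at most $L(4d+\alpha)\le5Ld$. Put $\ell=\ell_{k,a}$ and $\phi=\ell-\cK_r\ell$. There are four cases.
\begin{itemize}
\item If a full group $F$ starts after $k$, then $\ell=0$ on $F$, so $\phi=0$ on $E_F$.
\item If a full group $F$ ends before $k$, then on $E_F$,
\[
\phi(j,x)=a^\top x-a^\top(\bA-\varrho\bI_d)\bA^{-1}x=\varrho\,a^\top\bA^{-1}x .
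\]
Hence $|\phi|\le\beta$ there, and \eqref{eq:quad} gives $\int_{E_F}\phi^2\dd\mu\le\varrho$. All such groups together contribute at most $n\varrho=\beta^2$.
\item If $F$ is an active full group, then $\int_{E_F}\phi^2\dd\mu\le4\int_F(a^\top x)^2\dd\mu$ by \eqref{eq:contract}. By the first claim in (i), $|\phi|\le\beta+\{\alpha\int_F(a^\top x)^2\dd\mu\}^{1/2}$ on $E_F$.
\item On a remainder group, $\phi=\ell$, so $|\phi|\le|a^\top x|\le\beta$.
\end{itemize}
Combining the four cases proves (ii). \qed

\subsection{Lemma \ref{lem:moment} and its Proof}

\begin{lemma}\label{lem:moment}
Let $\Gamma\sim N(0,\bC)$ be independent of $\zeta$, and let $s\ge L$. For $j\in[n]$, let the scalar $o_j$ and the paths $v_j,w_j$ be functions of those $\zeta_i$ with $|i-j|\le1$. Suppose that
\[
|o_j|\le b,\qquad\sum_j\E o_j^2\le Q,\qquad\max\{|v_j|_\bC,|w_j|_\bC\}\le\eta\le2/\sqrt s .
\]
Suppose also that, for some $R\ge1$ and all $z$, both $\sum_j\E\langle v_j,z\rangle^2$ and $\sum_j\E\langle w_j,z\rangle^2$ are at most $R|z|_\bC^2$. Then the variable in \eqref{eq:U} satisfies
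\[
\|U(o,v,w)\|_s\lesssim s\eta\sqrt{RQ}+sb .
\]
\end{lemma}

\textbf{Proof.} For fixed $v,w$ of norm at most $\eta$, we have $\|\Lambda(w)\|_{2s}=e^{(2s-1)|w|_\bC^2/2}\le e^4$. Also $1-\Lambda(w)=\int_0^1\psi(w,uw)\dd u$. H\"older's inequality therefore gives
\begin{equation}\label{eq:psimom}
\|\psi(v,w)\|_s+\|\Lambda(w)-1\|_s\lesssim\sqrt s\,\eta .
\end{equation}
Write $\psi_j=\psi(v_j,w_j)$ and $U=U_1+U_2(\Gamma)$, where
\[
U_1=\sum_j(o_j\psi_j-\E_\zeta[o_j\psi_j]),\qquad U_2(\Gamma)=\sum_j\E_\zeta\big[o_j\{\psi_j-\langle v_j,\Gamma\rangle\}\big].
\]

Given $\Gamma$, the terms of $U_1$ are centered, and they are independent within each residue class of $j$ modulo $3$. We apply (F1) conditionally on $\Gamma$ and then take the $L^s$ norm in $\Gamma$. By Minkowski's inequality and \eqref{eq:psimom},
\[
\|U_1\|_s\lesssim\sqrt s\,\Big\|\sum_j\E_\zeta[o_j^2\psi_j^2]\Big\|_{s/2}^{1/2}+s\Big(\sum_j\E|o_j\psi_j|^s\Big)^{1/s}\lesssim s\eta\sqrt Q+s^{3/2}\eta\,b\,n^{1/s}.
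\]
The last term is at most $4sb$.

For fixed $v,w$ we have $\E\psi(v,w)=0$, so $\E U_2=0$. The gradient of $U_2$ with respect to the inner product $\langle\cdot,\cdot\rangle$ is
\[
\nabla U_2=\sum_j\E_\zeta\big[o_j\{(\Lambda(w_j)-1)v_j-\psi_jw_j\}\big].
\]
Pairing with a unit vector and using the Cauchy--Schwarz inequality gives
\[
|\nabla U_2|_\bC\le\sqrt R\,\Big\{\Big(\sum_j\E_\zeta\big[o_j^2(\Lambda(w_j)-1)^2\big]\Big)^{1/2}+\Big(\sum_j\E_\zeta[o_j^2\psi_j^2]\Big)^{1/2}\Big\}.
\]
By Minkowski's inequality and \eqref{eq:psimom}, the right side has $L^s$ norm $\lesssim\eta\sqrt{sRQ}$. Fact (F2) now gives $\|U_2\|_s\lesssim s\eta\sqrt{RQ}$. \qed

\subsection{Lemma \ref{lem:transfer} and its Proof}

\begin{lemma}\label{lem:transfer}
Let $S_1,\dots,S_n$ be centered square-integrable vectors in $\R^d$, and let $\zeta_0,\dots,\zeta_n$ be independent. For $l\in[n]$, let $H_l$ be a centered function of $(\zeta_{l-1},\zeta_l)$ with $\|H_l\|_{2L}\le B$. Suppose that, for deterministic integers $l(k)\in\{0,\dots,n\}$,
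\[
\Big\|\max_k\Big|S_k-\sum_{l\le l(k)}H_l\Big|_*\Big\|_2\le\Delta .
\]
Then $(S_k)$ has a Gaussian analogue with $\Delta_n\lesssim L^4B\sqrt d+\sqrt L\,\Delta$.
\end{lemma}

\textbf{Proof.} Let $\bar H_l$ be the centered version of $H_l\one\{|H_l|_*\le2B\}$. Then $|\bar H_l|_*\le4B$. Moreover $\E[|H_l|_*^2\one\{|H_l|_*>2B\}]\le4B^22^{-2L}$, so $\sum_l\|H_l-\bar H_l\|_2\le4B$. Put $J_l=\E(\bar H_{l+1}\mid\zeta_l)$ for $0\le l<n$, $J_n=0$, and
\[
D_l=\bar H_l-J_{l-1}+J_l .
\]
These vectors satisfy \eqref{eq:core} with bound $12B$, and the terms $J_l$ telescope. Hence $\mathcal D_k=S_k-\sum_{l\le l(k)}D_l$ satisfies $\|\mathcal D_k\|_2\le\Delta+12B$ for every $k$, and the same bound holds for $\|\max_k|\mathcal D_k|_*\|_2$.

Let $(Y_l)$ be given by Theorem~\ref{thm:core} with $s=L$. Since the $D_l$ are uncorrelated, $(Y_l)$ is Gaussian with the covariance structure of $(D_l)$. By conditional sampling, we can construct $(T_k)$ so that $((T_k),(Y_l))$ is centered Gaussian with the covariance structure of $((S_k),(D_l))$. Then $\mathcal D_k^g=T_k-\sum_{l\le l(k)}Y_l$ is Gaussian with the covariance matrix of $\mathcal D_k$.

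For the Euclidean norm, Minkowski's inequality gives $\|\mathcal D_k^g\|_L\lesssim\sqrt L\,\|\mathcal D_k\|_2$. For the maximum norm, each coordinate of $\mathcal D^g_k$ has standard deviation at most $\|\mathcal D_k\|_2$. Since $(nd)^{1/L}\le4$, in both cases
\[
\big\|\max_k|\mathcal D_k^g|_*\big\|_2\lesssim\sqrt L\,(\Delta+B).
\]
The lemma follows from Theorem~\ref{thm:core} and the identity $S_k-T_k=\mathcal D_k+\sum_{l\le l(k)}(D_l-Y_l)-\mathcal D_k^g$. \qed

\end{document}
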